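\documentclass[oneside,english]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\com}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Inapproximability of entanglement cost and Holevo capacity]{Optimal inapproximability of entanglement cost and Holevo capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, under the gap exponential time hypothesis, no polynomial-time algorithm distinguishes separable states from states whose entanglement cost is almost as large as the smaller local dimension permits. We obtain the same extreme gap for the minimum output entropy, the Holevo capacity and the classical capacity of a quantum channel. For each of these quantities, and for the entanglement of formation, returning the midpoint of the possible range is therefore asymptotically optimal in the worst case. The main ingredient is a subspace built from a Boolean formula. It contains an almost product vector if the formula is satisfiable, and all its tensor powers are almost maximally entangled if the formula is far from satisfiable.
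\end{abstract}

\maketitle

\section{Introduction}

Gurvits \cite{Gur} proved that it is NP-hard to decide whether a bipartite density matrix is separable. Gharibian \cite{Gha} showed that the problem remains NP-hard when the state is promised to be either separable or at inverse polynomial distance from the separable set. From this, Huang \cite{Hua} deduced that the entanglement of formation, the entanglement cost and several other entanglement measures are NP-hard to compute to inverse polynomial accuracy. Beigi and Shor \cite{BS} had obtained the corresponding result for the Holevo capacity.

These theorems concern very small errors, and they leave open whether one can efficiently get even a rough estimate of the amount of entanglement or of the capacity. The dependence of the complexity of separability on the accuracy is Problem 44 in the list \cite{OQP}. There are nontrivial algorithms at constant accuracy. Separability can be tested in quasipolynomial time in the one-way LOCC norm \cite{BCY}, in polynomial time in the Euclidean norm \cite{Mal}, and in subexponential time in the trace norm \cite{JWX}. In the other direction, Harrow and Montanaro \cite{HM} proved that, under the exponential time hypothesis, neither linear optimization over separable states nor the minimum output entropy admits a polynomial-time approximation to constant accuracy.

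The purpose of this paper is to determine the best worst-case error achievable in polynomial time, measured against the range of the quantity to be estimated. We begin with the definitions.

Logarithms are to base $2$, and $S(\rho)=-\Tr\rho\log\rho$. Let $\rho$ be a state on $\com^N\otimes\com^d$, where $2\le N\le d$. It is \emph{separable} if it is a convex combination of product states. Its \emph{entanglement of formation} \cite{BDSW} and \emph{entanglement cost} are
\[
E_F(\rho)=\min\Big\{\sum_i p_i\,S(\Tr_{\com^d}w_iw_i^*):\ \rho=\sum_i p_iw_iw_i^*\Big\},\qquad
E_C(\rho)=\lim_{k\to\infty}\frac{E_F(\rho^{\otimes k})}{k},
\]
where the $w_i$ are unit vectors and $p_i\geq0$. By \cite{HHT}, $E_C(\rho)$ is the asymptotic number of Bell pairs per copy needed to prepare $\rho$. One has $0\le E_C\le E_F\le\log N$.

Let $\Phi$ be a quantum channel with output dimension $N\ge2$. Put
\[
S_{\min}(\Phi)=\min_\rho S(\Phi(\rho)),\qquad
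\chi(\Phi)=\max_{(p_i,\rho_i)}\Big\{S\Big(\sum_ip_i\Phi(\rho_i)\Big)-\sum_ip_iS(\Phi(\rho_i))\Big\}.
\]
These are the \emph{minimum output entropy} and the \emph{Holevo capacity}. Their regularizations are $S^\infty_{\min}(\Phi)=\lim_k S_{\min}(\Phi^{\otimes k})/k$ and the \emph{classical capacity} $C(\Phi)=\lim_k\chi(\Phi^{\otimes k})/k$. One has $0\le S_{\min}^\infty\le S_{\min}\le\log N$ and $0\le\chi\le C\le\log N$. States and channels are always given explicitly, by rational density matrices and rational Choi matrices.

Our complexity assumption is the deterministic form of the gap exponential time hypothesis of Dinur \cite{Din} and of Manurangsi and Raghavendra \cite{MR}. The bound on occurrences in the following statement is no restriction, by the linear-size reduction of \cite{PY}.

\medskip
\noindent\textbf{Gap-ETH.} \emph{There are $\e,\gamma_0>0$ and an integer $D$ with the following property. Consider $3$-CNF formulas with $n$ clauses in which each variable occurs at most $D$ times. No deterministic algorithm running in time $O(2^{\gamma_0n})$ distinguishes the satisfiable formulas from those in which every assignment violates more than $3\e n$ clauses.}
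\medskip

We can now state the main result.

\begin{thm}\label{main}
Assume Gap-ETH, and let $0<\delta<1/2$. None of the following promise problems has a deterministic polynomial-time algorithm.
\begin{enumerate}[{\rm(i)}]
\item Given a state $\rho$ on $\com^N\otimes\com^d$ with $2\le N\le d$, decide whether
\[
\rho\text{ is separable}\qquad\text{or}\qquad E_C(\rho)\ge(1-\delta)\log N.
\]
\item Given a channel $\Phi$ with output dimension $N$, decide whether
\[
S_{\min}(\Phi)\le\delta\log N\qquad\text{or}\qquad S^\infty_{\min}(\Phi)\ge(1-\delta)\log N.
\]
\item Given a channel $\Psi$ with output dimension $N$, decide whether
\[
\chi(\Psi)\ge(1-\delta)\log N\qquad\text{or}\qquad C(\Psi)\le\delta\log N.
\]
\end{enumerate}
\end{thm}

It follows that for no $c<1/2$ can any of $E_F$, $E_C$, $S_{\min}$, $S_{\min}^\infty$, $\chi$, $C$ be approximated in polynomial time with additive error $c\log N$. The constant is sharp, since the answer $\frac12\log N$ always has error at most $\frac12\log N$. Part (iii) also excludes every constant-factor approximation of the two capacities. Since $E_F$ is at most the logarithm of the Schmidt number, part (i) shows that the Schmidt number cannot be approximated within a factor $N^{1-\delta}$.

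The closest earlier work is \cite{HM}. Parallel repetition enlarges the entropy gap obtained there, but it multiplies the logarithm of the output dimension by the same factor, so the gap remains a vanishing fraction of $\log N$. For states there is a second obstacle. The general reductions from linear optimization to weak membership lose polynomial factors in the accuracy, so a large gap for optimization does not pass to the evaluation of an entanglement measure. To our knowledge, Theorem \ref{main} is the first hardness result for these quantities whose gap covers almost the whole range. In our instances $d$ is much larger than $N$; see Remark \ref{remdim}.

The proof uses several known ideas. Storing a labeling in a superposition, and checking it by swap, uniformity and consistency tests, goes back to Blier and Tapp \cite{BT} and Aaronson \emph{et al.} \cite{ABDFS}. Iterating separable tests is a device of \cite{Pia,HM}. Broadbent and Grilo \cite{BG} used locally simulatable proofs to write down density matrices without knowing a witness. Our simulatable encoding is a classical one, made from bivariate secret sharing \cite{BGW} in the manner of \cite{IKOS}. Measuring auxiliary copies and applying the chain rule is the method of Brand\~ao and Harrow \cite{BH}.

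Two further steps produce the maximal gap. First, we let the small system consist of a block index together with a content of bounded dimension. Almost all of its dimension then comes from the index, and we show that unsatisfiability destroys the coherence of this index. Second, we prove an entropy inequality with quantum side information that carries the bound to all tensor powers. Such a step is needed because the minimum output entropy is not additive \cite{Has}.

Section \ref{prelim} collects background facts and describes the encoding of formulas. Section \ref{key} proves two key lemmas and states Theorem \ref{subspace} on a highly entangled subspace. That theorem is proved in Section \ref{proofsub}, and Theorem \ref{main} is deduced from it in Section \ref{proofmain}.

\section{Preliminaries}\label{prelim}

\subsection{Entropy and expanders}
All Hilbert spaces are finite dimensional. We write $S(A|R)$ for conditional entropy and $I(A:R)$ for mutual information. We use freely the chain rules, strong subadditivity and other standard facts from \cite{Wat}. For positive operators, let $\mathsf D(\rho\|\rho')=\Tr\rho(\ln\rho-\ln\rho')$. The Gibbs variational principle and the Golden--Thompson inequality give, for states $\rho,\rho'$ and any $T>0$,
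\begin{equation}\label{var}
\mathsf D(\rho\|\rho')\ge\Tr\rho\ln T-\ln\Tr\rho'T.
\end{equation}
We need the following consequence of Winter's continuity bound for the entanglement cost \cite{Win}. If $\rho,\rho'$ are states on $\com^N\otimes\com^d$ with $N\le d$ and $\frac12\|\rho-\rho'\|_1\le\zeta\le1$, then
\begin{equation}\label{cont}
|E_C(\rho)-E_C(\rho')|\le2\sqrt{2\zeta}\,\log N+2.
\end{equation}

For every $\lambda>0$ there is an integer $r$ such that, for all $B$, one can construct in polynomial time an $r$-regular multigraph on $B$ vertices whose nontrivial normalized eigenvalues have modulus at most $\lambda$; see \cite{HLW}. Take $\lambda=\sqrt{\beta\e}$. The expander mixing lemma then gives:
\begin{equation}\label{expand}
\text{every set of at least $\beta B$ vertices has at least $(1-\e)B$ neighbors.}
\end{equation}

\subsection{A locally simulatable encoding}\label{encoding}
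Fix a $3$-CNF formula, an integer $\tau\ge1$ and a prime $q>3\tau+1$. We regard $\tau$ and $q$ as constants. Let $\mathcal I=\{1,\dots,3\tau+1\}\subset\F_q$. For a clause $c$, let $P_c$ be the product of the factors $x-1$ over its positive literals $x$ and of the factors $x$ over its negative literals $\neg x$.

A \emph{symbol} is a variable or a clause. Put $d_x=\tau$ for a variable $x$ and $d_c=3\tau-1$ for a clause $c$. A \emph{position} is a pair $(c,i)$, where $c$ is a clause and $i\in\mathcal I$. It \emph{carries} the symbol $c$ and the variables of $c$. A \emph{label} of $(c,i)$ is a family $u=(u_y)$ of polynomials in $\F_q[Y]$, one for each symbol $y$ that it carries, such that $\deg u_y\le d_y$ and
\begin{equation}\label{label}
i\,u_c(0)=P_c\big((u_x(0))_{x\in c}\big).
\end{equation}
Two labeled positions $(c,i,u)$ and $(c',i',u')$ \emph{conflict} if they have the same position and different labels, or if $u_y(i')\ne u'_y(i)$ for some symbol $y$ carried by both.

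\begin{lemma}\label{sound}
Let $\mathcal C$ be a set of clauses. If the positions in $\mathcal C\times\mathcal I$ can be labeled without conflicts, then some assignment satisfies all clauses of $\mathcal C$.
\end{lemma}

\begin{proof}
Write $u^{c,i}$ for the label of $(c,i)$. Let $y$ be a symbol carried by these positions, and fix $c_y\in\mathcal C$ whose positions carry $y$. Choose interpolation weights $a_k$ such that $v(0)=\sum_{k=1}^{d_y+1}a_kv(k)$ whenever $\deg v\le d_y$. Set $f_y=\sum_ka_ku_y^{c_y,k}$, a polynomial of degree at most $d_y$. For every position $(c,i)\in\mathcal C\times\mathcal I$ carrying $y$,
\[
u^{c,i}_y(0)=\sum_ka_ku_y^{c,i}(k)=\sum_ka_ku_y^{c_y,k}(i)=f_y(i).
\]
By \eqref{label}, for $c\in\mathcal C$ the polynomial $P_c((f_x(X))_{x\in c})-Xf_c(X)$ vanishes on $\mathcal I$. Its degree is at most $3\tau$, so it is zero. Hence $P_c((f_x(0))_{x\in c})=0$. Declaring $x$ true exactly when $f_x(0)=1$ satisfies every $c\in\mathcal C$.
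\end{proof}

Conversely, a satisfying assignment $(z_x)$ with values in $\{0,1\}$ gives a random labeling $\Lambda$ as follows. Draw independent uniform polynomials $f_x$ of degree at most $\tau$ with $f_x(0)=z_x$. For each clause put $f_c(X)=P_c((f_x(X))_{x\in c})/X$, which is a polynomial of degree at most $d_c$. Then, independently for each symbol $y$, draw a uniform symmetric polynomial $F_y(X,Y)$ of degree at most $d_y$ in each variable subject to $F_y(X,0)=f_y(X)$. One such polynomial is $f_y(X)+f_y(Y)-f_y(0)$. Finally give $(c,i)$ the label $\Lambda(c,i)=(F_y(i,Y))_y$. Condition \eqref{label} holds, and there are no conflicts because each $F_y$ is symmetric.

\begin{lemma}\label{simulate}
There is a polynomial-time algorithm with the following property. Its input is the formula and a list of labeled positions in which each symbol is carried by at most $\tau$ positions. Its output is a rational number. For every satisfying assignment, this number is the probability that the associated labeling $\Lambda$ agrees with the list.
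\end{lemma}

\begin{proof}
If the list prescribes two different polynomials for the same symbol and the same index $i$, return $0$. Otherwise it prescribes polynomials $u_{y,i}$ for $i\in\mathcal I_y$, where $|\mathcal I_y|\le\tau\le d_y$. Let $\pi_y(f)$ be the probability that a uniform symmetric $F$, of degree at most $d_y$ in each variable and with $F(X,0)=f(X)$, satisfies $F(i,Y)=u_{y,i}(Y)$ for all $i\in\mathcal I_y$. This probability vanishes unless
\begin{equation}\label{values}
f(i)=u_{y,i}(0)\qquad(i\in\mathcal I_y).
\end{equation}
Suppose that $f$ and $f'$ both satisfy \eqref{values}. Then $f'-f=Zg$ for a polynomial $g$, where $Z(X)=\prod_{i\in\mathcal I_y}(1-X/i)$. Adding
\[
Z(X)Z(Y)\big(g(X)+g(Y)-g(0)\big)
\]
to $F$ preserves its symmetry, the degree bounds and the rows $F(i,Y)$ for $i\in\mathcal I_y$, and it changes $F(X,0)$ from $f$ to $f'$. So $\pi_y(f)$ takes a single value $\pi_y$ on the solutions of \eqref{values}. This value can be found by an enumeration of constant size.

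The values $f_x(i)$, for variables $x$ and $i\in\mathcal I_x$, are independent and uniform. If they satisfy \eqref{values}, then so does each $f_c$, by \eqref{label}. The required probability is therefore $\prod_xq^{-|\mathcal I_x|}\prod_y\pi_y$, an expression that does not involve the assignment.
\end{proof}

\section{Two key lemmas}\label{key}

From now on $\e$ and $D$ are the constants in Gap-ETH. We call a formula with $n$ clauses \emph{far} if every assignment violates more than $2\e n$ of them.

\subsection{Overlap with product vectors}
Suppose that $n=\ell m$, and divide the clauses into $m$ \emph{chunks} of size $\ell$. Let $\mathcal P_j$ be the set of positions belonging to chunk $j$. Let $H_j$ be the Hilbert space with orthonormal basis $e_{p,u}$, where $p\in\mathcal P_j$ and $u$ is a label of $p$. Then
\begin{equation}\label{hbound}
h:=\max_j\dim H_j\le\ell(3\tau+1)q^{6\tau+3}.
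\end{equation}
Let $U_j\subset H_j$ be the subspace of vectors $\psi$ for which $\sum_u\psi(p,u)$ does not depend on $p\in\mathcal P_j$.

A copy of $H_j$ is called a \emph{register of type $j$}. A vector in a tensor product of registers is \emph{consistent} if it has the following three properties:
\begin{enumerate}[(a)]
\item each register of type $j$ is supported in $U_j$;
\item the vector is invariant under the exchange of any two registers of the same type;
\item its coordinate vanishes at every basis vector in which two registers hold conflicting labeled positions.
\end{enumerate}
These are linear conditions with integer coefficients, and each involves at most two registers. We use the same word when auxiliary tensor factors are present. A consistent vector remains consistent if some registers are regarded as auxiliary, or are contracted against an arbitrary vector.

For a labeling $\Lambda$ without conflicts, put
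\begin{equation}\label{honest}
\psi_j^\Lambda=|\mathcal P_j|^{-1/2}\sum_{p\in\mathcal P_j}e_{p,\Lambda(p)}.
\end{equation}
Any tensor product of such vectors, with the same $\Lambda$ and with repetitions allowed, is consistent. The first key lemma says that for a far formula no product vector comes close to being consistent. Write $H_J=\bigotimes_{j\in J}H_j$.

\begin{lemma}\label{overlap}
Suppose that the formula is far, and put $\kappa=h^{-6}/256$. Let $J$ be a set of at least $(1-\e)m$ chunks, and let $\mathcal X,\mathcal Y$ be auxiliary spaces. For every consistent $w\in(H_J\otimes\mathcal X)\otimes(H_J\otimes\mathcal Y)$ and every $a\in H_J\otimes\mathcal X$,
\[
\|(a^*\otimes\one)w\|^2\le e^{-\kappa\e m/2}\,\|a\|^2\|w\|^2.
\]
\end{lemma}

\begin{proof}
For any set $J$ of chunks, let $\Pi_J$ be the projection onto the consistent vectors of $H_J\otimes H_J$. Let $\lambda(J)\le1$ be the maximum of $\langle a\otimes b,\Pi_J(a\otimes b)\rangle$ over unit vectors $a,b\in H_J$. By linearity, the same bound holds for mixed product states, and hence in the presence of auxiliary factors. So it suffices to show that $\lambda(J)\le e^{-\kappa\e m/2}$ when $|J|\ge(1-\e)m$. This follows by at least $\e m/2$ applications of the following claim: \emph{if $|J|\ge(1-2\e)m$, then one can remove at most two chunks from $J$ to obtain a set $J'$ with}
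\begin{equation}\label{step}
\lambda(J)\le(1-\kappa)\lambda(J').
\end{equation}

Let $a,b$ attain $\lambda(J)$, which we may assume positive. By (a) we have $a\in\bigotimes_{j\in J}U_j$. We shall find a projection $T$, acting on the registers of at most two types, such that
\begin{itemize}
\item $T$ fixes all consistent vectors;
\item $T=\sum_kX_k\otimes Y_k$ across the two sides, with $X_k,Y_k\ge0$;
\item $\langle a\otimes b,T(a\otimes b)\rangle\le1-\kappa$.
\end{itemize}
This suffices. Indeed, let $J'$ be the set of remaining types, so that $\Pi_J\le T\otimes\Pi_{J'}$. Let $\widetilde a_k$ and $\widetilde b_k$ be the positive operators on $H_{J'}$ obtained from $X_kaa^*$ and $Y_kbb^*$ by tracing out the removed registers. Then
\[
\lambda(J)\le\sum_k\Tr\Pi_{J'}(\widetilde a_k\otimes\widetilde b_k)\le\lambda(J')\sum_k\Tr\widetilde a_k\Tr\widetilde b_k\le(1-\kappa)\lambda(J').
\]

Put $\vartheta=h^{-3/2}/2$, so that $\kappa=\vartheta^4/16$. Let $a_j,b_j$ be the marginals of $aa^*,bb^*$ on $H_j$. If $\Tr a_jb_j\le1-2\kappa$ for some $j\in J$, let $T$ be the projection onto $\Sym^2(H_j)$. It is a positive combination of operators $\varphi\varphi^*\otimes\varphi\varphi^*$, and its expectation is $(1+\Tr a_jb_j)/2\le1-\kappa$.

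Otherwise, for each $j\in J$ the largest eigenvalue of $a_j$ exceeds $1-2\kappa$. A corresponding unit eigenvector $\psi_j$ lies in $U_j$ and satisfies $\langle\psi_j,b_j\psi_j\rangle\ge1-4\kappa$. Thus both $a_j$ and $b_j$ are within trace distance $2\sqrt\kappa=\vartheta^2/2$ of $\psi_j\psi_j^*$. Call $(p,u)$, with $p\in\mathcal P_j$, \emph{heavy} if $|\psi_j(p,u)|\ge\vartheta$. At a heavy pair, the diagonal entries of $a_j$ and $b_j$ are at least $\vartheta^2/2$.

We show that two heavy pairs conflict. This is clear if some position has two heavy labels, so assume that none has. Each $\psi_j$ has a coordinate $(p,u)$ of modulus at least $h^{-1/2}$, and therefore
\[
\Big|\sum_{u'}\psi_j(p,u')\Big|\ge h^{-1/2}-h\vartheta=h\vartheta .
\]
Since $\psi_j\in U_j$, the same bound holds at every position of $\mathcal P_j$. Hence every position in the chunks of $J$ has a heavy label. These chunks contain at least $(1-2\e)n$ clauses and the formula is far, so Lemma \ref{sound} gives a conflict.

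Let $(p,u)$ in chunk $j$ and $(p',u')$ in chunk $j'$ be conflicting heavy pairs, where possibly $j=j'$. Let $X$ be the projection onto $e_{p,u}$ in the left register of type $j$, and let $Y$ be the projection onto $e_{p',u'}$ in the right register of type $j'$. Then
\[
T=\one-X\otimes Y=(\one-X)\otimes\one+X\otimes(\one-Y)
\]
fixes consistent vectors by (c). Its expectation is at most $1-\vartheta^4/4\le1-\kappa$. This proves \eqref{step}.
\end{proof}

\subsection{Entropy with quantum side information}
Let $A=\com^N$. Fix a finitely supported random vector $g\in\com^N$ whose moments up to order six agree with those of the standard complex Gaussian vector. Such a vector is obtained by Gaussian quadrature in each real coordinate. Since $\E gg^*=\one$, the operators $\mathbb P(g=v)\,vv^*$ form a measurement on $A$. We call it the \emph{Gaussian measurement} and denote its outcome by $G$.

The second key lemma says that if $A$ has a flat spectrum and a system $R$ knows very little about $G$, then $A$ has large entropy even conditionally on $R$. The estimate does not depend on the dimension of $R$.

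\begin{lemma}\label{entropy}
Let $\sigma$ be a state on $A\otimes R$, let $1\le K\le N$ be an integer, and let $f$ be the sum of the $K$ largest eigenvalues of $\sigma_A$. Then
\[
S(A|R)\ge\log K-2\Big(f+\sqrt{32K\,I(G:R)}\Big)\log N-3 .
\]
\end{lemma}

\begin{proof}
Define
\begin{equation}\label{sdp}
\mu=\max\{\Tr Q\sigma:\ 0\le Q\le\one,\ \Tr_AQ\le K\one_R\}\in(0,1].
\end{equation}
We prove the two inequalities
\begin{equation}\label{two}
S(A|R)\ge\log K-2\mu\log N-3,\qquad \mu\le f+\sqrt{32K\,I(G:R)} .
\end{equation}

The program \eqref{sdp} is strictly feasible. By semidefinite duality there are $\xi\ge0$ on $R$ and $\Delta\ge0$ on $A\otimes R$ such that
\[
\sigma\le\one\otimes\xi+\Delta,\qquad K\Tr\xi+\Tr\Delta=\mu .
\]
Put $\omega=\xi+K^{-1}\Tr_A\Delta$ and $\Omega=\one\otimes\omega$. Then $\Tr\omega=\mu/K$ and $\sigma\le\Omega+\Delta$. The general inequality $\Delta\le N\,\one\otimes\Tr_A\Delta$ gives $\Delta\le NK\Omega$. We may therefore restrict $R$ to the support of $\omega$. By operator monotonicity, $\Theta=\ln(\Omega+\Delta)-\ln\Omega$ satisfies $0\le\Theta\le\ln(1+NK)\one$, and
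\[
\mathsf D(\sigma\|\Omega)\le\Tr\sigma\Theta\le\Tr\Omega\Theta+\Tr\Delta\Theta\le\mu+\mu\ln(1+NK).
\]
In the last step we used Klein's inequality in the form $\Tr\Omega\Theta=-\mathsf D(\Omega\|\Omega+\Delta)\le\Tr\Delta$. Since $\omega/\Tr\omega$ is a state,
\[
-S(A|R)\ln2\le\mathsf D(\sigma\|\Omega/\Tr\omega)\le\mu+\mu\ln(2N^2)+\ln(\mu/K).
\]
As $\mu\le1$, this gives the first inequality in \eqref{two}.

For the second inequality, let $Q$ attain \eqref{sdp}, and put $\nu=\Tr Q(\sigma-\sigma_A\otimes\sigma_R)\le1$. The operator $\Tr_R(Q(\one\otimes\sigma_R))$ lies between $0$ and $\one$ and has trace at most $K$. Hence $\Tr Q(\sigma_A\otimes\sigma_R)\le f$, and $\mu\le f+\nu$. We may assume that $\nu>0$.

For an operator $X=\sum_{i,j}e_ie_j^*\otimes X_{ij}$ on $A\otimes R$, write $X_g=\sum_{i,j}\overline{g_i}g_jX_{ij}$. With respect to the law of $g$, the joint state of $G$ and $R$ has density $\sigma_g$, and the product of its marginals has density $(\Tr\sigma_g)\sigma_R$. Set
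\[
V_g=Q_g-\Tr_AQ,\qquad Z=\Tr_A\big((\sigma_A\otimes\one)Q\big),\qquad Y_g=V_g-Z .
\]
Then $0\le Z\le\one$ and $Y_g\ge-2K\one$. Wick's formula gives
\begin{equation}\label{wick1}
\E(\Tr\sigma_g)Y_g=0,\qquad\E\Tr\sigma_gY_g=\nu,
\end{equation}
and
\begin{equation}\label{wick2}
\E\Tr\sigma_gV_g^2=\Tr\big(\sigma_R\Tr_AQ^2\big)+\Tr\sigma Q^2+\sum_{i,j,k}\Tr\sigma_{ij}Q_{ki}Q_{jk}.
\end{equation}
The first two terms of \eqref{wick2} are at most $K$ and $1$. For the third, put $L_i=(e_i^*\otimes\one)\sigma^{1/2}$, so that $\sigma_{ij}=L_iL_j^*$. The Cauchy--Schwarz inequality yields
\[
\Big|\sum_{i,j,k}\Tr(Q_{jk}L_i)(Q_{ik}L_j)^*\Big|\le\sum_{i,j,k}\|Q_{jk}L_i\|_2^2=\Tr\big(\sigma_R\Tr_AQ^2\big)\le K .
\]
Since $Y_g^2\le2V_g^2+2\one$, we obtain $\E\Tr\sigma_gY_g^2\le4K+4\le8K$.

Now take $\theta=\nu/(16K)$, so that $\theta Y_g\ge-\frac12\one$. Apply \eqref{var} to the joint state of $G,R$ and the product of its marginals, with the block diagonal operator $T=(\one+\theta Y_g)_g$. The last term of \eqref{var} vanishes by \eqref{wick1}. Using $\ln(1+x)\ge x-x^2$ for $x\ge-1/2$, we find
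\[
I(G:R)\ln2\ge\E\Tr\sigma_g\ln(\one+\theta Y_g)\ge\theta\nu-8K\theta^2=\frac{\nu^2}{32K}.
\]
This proves the second inequality in \eqref{two}.
\end{proof}

\subsection{A highly entangled subspace}\label{construction}
Fix rational numbers $\eta\in(0,1/10)$ and $\gamma>0$. We choose further constants, all independent of $n$, in the following order.
\begin{enumerate}[(1)]
\item Put $\beta=\eta^5/4$, and let $r$ be a degree for which \eqref{expand} can be achieved.
\item Put $\tau=2D(2r+1)$, and choose $q$ as in Subsection \ref{encoding}.
\item Using \eqref{hbound}, choose $\ell$ so large that $1+(r+1)\log h\le\gamma\ell$.
\item Using \eqref{hbound} again, choose an integer $s$ so large that $e^{-\kappa\e s/2}\le\eta/4$.
\end{enumerate}

Consider a formula with $n=\ell sB$ clauses, in which each variable occurs at most $D$ times. Divide its $m=sB$ chunks into $B$ \emph{bundles} of size $s$. Identify the bundles with the vertices of an $r$-regular multigraph satisfying \eqref{expand}. For a vertex $b$, let $C_b$ be the tensor product of one register for each chunk in each of the $r$ bundles adjacent to $b$, counted with multiplicity. Define
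\[
A=\bigoplus_{b=1}^BC_b,\qquad N=\dim A,\qquad E_0=\bigotimes_{j=1}^mH_j .
\]
Then $B\le N\le h^{rs}B$, so $N=\Theta(B)=\Theta(n)$.

A vector of $A^{\otimes t}$ has one component in $C_{b_1}\otimes\dots\otimes C_{b_t}$ for each tuple $(b_1,\dots,b_t)$. Let $\mathcal F_t\subset\Sym^t(A)$ consist of the symmetric vectors whose components vanish unless $b_1,\dots,b_t$ are distinct. Normalized symmetrization gives a unitary identification
\begin{equation}\label{fock}
\mathcal F_t\cong\bigoplus_{\substack{\Sigma\subset\{1,\dots,B\}\\|\Sigma|=t}}\ \bigotimes_{b\in\Sigma}C_b .
\end{equation}
Let $W_t\subset\mathcal F_t\otimes E_0$ be the subspace of vectors whose component in each $C_{b_1}\otimes\dots\otimes C_{b_t}\otimes E_0$ is consistent. Contracting one copy of $A$ against any vector maps $W_t$ into $W_{t-1}$.

Finally put
\[
M=\lceil\eta^4B\rceil,\qquad E=\mathcal F_{M-1}\otimes E_0,\qquad d=\dim E,\qquad W=W_M\subset A\otimes E .
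\]
By \eqref{fock} and the choice of $\ell$, for large $n$,
\begin{equation}\label{dim}
N\le d\le2^Bh^{(r+1)m}\le2^{\gamma n}.
\end{equation}
In the coordinates \eqref{fock}, a vector of $A\otimes E$ has components $w_{b,\Sigma}$ with $|\Sigma|=M-1$. It belongs to $W$ exactly when all these components are consistent, $w_{b,\Sigma}=0$ for $b\in\Sigma$, and the other components depend only on $\Sigma\cup\{b\}$ after reordering the tensor factors. These linear equations have integer coefficients. So the orthogonal projection $\Pi$ onto $W$ is a rational matrix that can be computed in time polynomial in $d$.

\begin{thm}\label{subspace}
For all sufficiently large $n$, the following holds for every far formula. Let $k\ge1$, and consider any state supported on $W^{\otimes k}\subset(A\otimes E)^{\otimes k}$. Its marginal on the $k$ copies $A_1,\dots,A_k$ of $A$ satisfies
\[
S(A_1\cdots A_k)\ge k(1-5\eta)\log N .
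\]
\end{thm}

\section{Proof of Theorem \ref{subspace}}\label{proofsub}

Throughout this section the formula is far and $n$ is large. Put
\[
K=\lfloor N/\log^2N\rfloor,\qquad L=\lceil\beta B\rceil .
\]
Then $1\le K\le L\le\eta M/2$.

\subsection{One copy}
We first show that the marginal on a single copy of $A$ has a flat spectrum.

\begin{proposition}\label{flat}
Let $M/2\le t\le M$. For every state supported on $W_t$, the $K$ largest eigenvalues of its marginal on one copy of $A$ have sum at most $2\eta$.
\end{proposition}

\begin{proof}
Let $w\in W_t$ be a unit vector, and let $P$ be the projection onto a subspace $V\subset A$ of dimension $K$. Let $\mu$ be the expectation of $P$ on one copy of $A$ in the state $w$. By linearity it suffices to prove that $\mu\le2\eta$.

We begin by showing that for every unit vector $\varphi=\bigoplus_b\varphi_b\in A$,
\begin{equation}\label{power}
\|((\varphi^{\otimes L})^*\otimes\one)w\|^2\le(\eta/4)^L .
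\end{equation}
For $\mathbf b=(b_1,\dots,b_L)$, let $w_{\mathbf b}$ be the component of $w$ in $(C_{b_1}\otimes\dots\otimes C_{b_L})\otimes(A^{\otimes(t-L)}\otimes E_0)$, and put $\varphi_{\mathbf b}=\varphi_{b_1}\otimes\dots\otimes\varphi_{b_L}$. If $w_{\mathbf b}\ne0$, then the $b_i$ are distinct. By \eqref{expand}, the left factor then contains registers of at least $(1-\e)m$ different types. The space $E_0$ contains a register of every type. Select one register on each side for each of these common types, and regard all other factors as auxiliary. Lemma \ref{overlap} and the choice of $s$ give
\[
\|(\varphi_{\mathbf b}^*\otimes\one)w_{\mathbf b}\|\le(\eta/4)^{B/2}\|\varphi_{\mathbf b}\|\,\|w_{\mathbf b}\| .
\]
Sum over $\mathbf b$ and apply the Cauchy--Schwarz inequality. Since $\sum_{\mathbf b}\|\varphi_{\mathbf b}\|^2=\sum_{\mathbf b}\|w_{\mathbf b}\|^2=1$ and $L\le B$, we obtain \eqref{power}.

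The projection onto $\Sym^L(V)$ equals $\binom{K+L-1}{L}\int(\varphi\varphi^*)^{\otimes L}\,d\varphi$, where $d\varphi$ is the uniform probability measure on the unit sphere of $V$. Since $w$ is symmetric and $K\le L$, it follows that
\begin{equation}\label{upper}
\langle w,(P^{\otimes L}\otimes\one)w\rangle\le4^L(\eta/4)^L=\eta^L .
\end{equation}
On the other hand, measure $\{P,\one-P\}$ on all $t$ copies of $A$, and let $X$ be the number of outcomes $P$. The outcomes are exchangeable and $\E X=t\mu$. By Jensen's inequality, the left side of \eqref{upper} equals
\[
\E\,\frac{X(X-1)\cdots(X-L+1)}{t(t-1)\cdots(t-L+1)}\ \ge\ \E\Big(\frac{X-L}{t}\Big)_+^L\ \ge\ \Big(\mu-\frac Lt\Big)_+^L .
\]
Hence $\mu\le\eta+L/t\le2\eta$.
\end{proof}

\subsection{Tensor powers}
Proposition \ref{flat} continues to apply after up to half of the copies of $A$ have been measured. We use these measurements to make the mutual information in Lemma \ref{entropy} small.

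\begin{proof}[Proof of Theorem \ref{subspace}]
View each of the $k$ factors $W$ as a subspace of $A^{\otimes M}\otimes E_0$, with $A_i$ the first copy of $A$ in the $i$-th factor. Put $T=\lfloor M/2\rfloor$. In round $t=1,\dots,T$, go through $i=1,\dots,k$ in order, apply the Gaussian measurement to copy number $t+1$ in factor $i$, and discard that copy. Let $G_{t,i}$ be the outcome, and let $\mathcal H_{t,i}$ be the list of all earlier outcomes. These operations do not change the marginal on $A_1\cdots A_k$.

Write $A_{<i}=A_1\cdots A_{i-1}$ and $I_{t,i}=I(G_{t,i}:A_{<i}\,|\,\mathcal H_{t,i})$. The outcomes are classical, so the chain rule gives
\begin{equation}\label{budget}
\sum_{t,i}I_{t,i}\le\sum_{t,i}I(G_{t,i}:A_1\cdots A_k\,|\,\mathcal H_{t,i})\le S(A_1\cdots A_k)\le k\log N .
\end{equation}
Condition on a value of $\mathcal H_{t,i}$. What remains of factor $i$ is then supported on $W_{M-t+1}$. By Proposition \ref{flat}, the $K$ largest eigenvalues of the conditional state of $A_i$ have sum at most $2\eta$. By symmetry, the joint state of $A_i$ and $A_{<i}$ equals the joint state of copy $t+1$ in factor $i$ and $A_{<i}$. So we can apply Lemma \ref{entropy} with $R=A_{<i}$ and $G=G_{t,i}$. Averaging over $\mathcal H_{t,i}$, and using strong subadditivity and the concavity of the square root, we get
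\[
S(A_i|A_{<i})\ge S(A_i|A_{<i}\mathcal H_{t,i})\ge\log K-2\big(2\eta+\sqrt{32KI_{t,i}}\big)\log N-3 .
\]
Now average over $t$ and $i$. By \eqref{budget},
\[
\frac1kS(A_1\cdots A_k)\ge\log K-2\Big(2\eta+\sqrt{\frac{32K\log N}{T}}\Big)\log N-3 .
\]
Here $T=\Theta(N)$, so the square root tends to $0$ as $n\to\infty$. Also $\log K=(1-o(1))\log N$. The right side is therefore $(1-4\eta-o(1))\log N$, uniformly in $k$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Fix a rational $\eta$ with $0<\eta\le\delta/8$. For each rational $\gamma>0$, we reduce the problem in Gap-ETH to each of the problems (i)--(iii) in time $O(2^{c_0\gamma n})$, where $c_0$ is an absolute constant. A polynomial-time algorithm for one of these problems would then decide the gap problem in time $O(2^{c_1\gamma n})$, with $c_1$ independent of $\gamma$. Taking $\gamma<\gamma_0/c_1$ contradicts Gap-ETH.

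Choose the constants of Subsection \ref{construction}. Delete fewer than $\ell s$ clauses, so that the number of clauses becomes a multiple of $\ell s$. A satisfiable formula stays satisfiable. For large $n$, a formula of the other kind becomes far. By \eqref{dim}, it is enough to give reductions that run in time polynomial in $d$.

\subsection{States}
Suppose first that the formula is satisfiable, and let $\Lambda$ be the random labeling of Subsection \ref{encoding}. Let $v_b\in C_b$ and $v_0\in E_0$ be the unit vectors with $\psi_j^\Lambda$ from \eqref{honest} in every register of type $j$. In the coordinates \eqref{fock}, define unit vectors
\[
x_\Lambda=B^{-1/2}\bigoplus_{b=1}^Bv_b\in A,\qquad
y_\Lambda=\binom B{M-1}^{-1/2}\bigoplus_{|\Sigma|=M-1}\Big(\bigotimes_{b\in\Sigma}v_b\Big)\otimes v_0\in E .
\]
The components of $x_\Lambda\otimes y_\Lambda$ with $b\notin\Sigma$ form a vector of $W$, and those with $b\in\Sigma$ are orthogonal to $W$. Thus
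\begin{equation}\label{complete}
\|\Pi(x_\Lambda\otimes y_\Lambda)\|^2=1-\frac{M-1}B\ge1-\eta^4 .
\end{equation}
Consider the separable state
\[
\rho_0=\E\,\big(x_\Lambda x_\Lambda^*\otimes y_\Lambda y_\Lambda^*\big).
\]
Each entry of $\rho_0$ is a fixed rational normalization times the probability that $\Lambda$ agrees with all the labeled positions in its row index and its column index. A basis vector of $A\otimes E$ involves at most $2r+1$ registers of any one type. So the two indices together contain at most $2(2r+1)$ positions from each clause, and each symbol is carried by at most $2D(2r+1)=\tau$ of these positions. By Lemma \ref{simulate}, the entries of $\rho_0$ can be computed from the formula alone.

The reduction is now as follows. Given any formula, compute a matrix $\rho$ by this recipe. Check, in exact rational arithmetic, that $\rho$ is a density matrix and that
\begin{equation}\label{check}
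\Tr\Pi\rho\ge1-\eta^4 .
\end{equation}
If both checks succeed, output $\rho$. Otherwise output a maximally entangled state of Schmidt rank $N$ on $A\otimes E$.

If the formula is satisfiable, then $\rho=\rho_0$. The checks succeed by \eqref{complete}, and the output is separable.

Suppose that the formula is far. If a check fails, the output has entanglement cost $\log N$. If both succeed, put $\rho'=\Pi\rho\Pi/\Tr\Pi\rho$. By \eqref{check} and the gentle measurement lemma, $\frac12\|\rho-\rho'\|_1\le\eta^2$. Every vector in a pure-state decomposition of $(\rho')^{\otimes k}$ lies in $W^{\otimes k}$. So Theorem \ref{subspace} gives $E_C(\rho')\ge(1-5\eta)\log N$. By \eqref{cont}, for large $n$,
\[
E_C(\rho)\ge(1-5\eta-2\sqrt2\,\eta)\log N-2\ge(1-8\eta)\log N\ge(1-\delta)\log N .
\]
This proves (i).

\subsection{Channels}
Define a channel from $A\otimes E$ to $A$ by
\[
\Phi(\omega)=\Tr_E(\Pi\omega\Pi)+\Tr\big((\one-\Pi)\omega\big)\,\frac{\one}{N}.
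\]
Its Choi matrix is rational and can be computed in time polynomial in $d$.

Suppose that the formula is satisfiable. Fix an outcome of $\Lambda$, and let $w$ be the normalization of $\Pi(x_\Lambda\otimes y_\Lambda)$. By \eqref{complete}, $\langle x_\Lambda,\Phi(ww^*)x_\Lambda\rangle\ge1-\eta^4$. Hence, for large $n$,
\begin{equation}\label{yes}
S_{\min}(\Phi)\le S(\Phi(ww^*))\le\eta^4\log N+1\le\delta\log N .
\end{equation}
Suppose instead that the formula is far. Every output of $\Phi^{\otimes k}$ is a mixture of states of the following form: on some $k'\le k$ of the factors it is the marginal of a state supported on $W^{\otimes k'}$, and it is tensored with $\one/N$ on each remaining factor. By Theorem \ref{subspace} and the concavity of entropy,
\begin{equation}\label{no}
S_{\min}(\Phi^{\otimes k})\ge k(1-\delta)\log N\qquad(k\ge1).
\end{equation}
This proves (ii).

For (iii) we use the covariant extension of a channel, as in \cite{Sho}. Index a basis of $A$ by $0,\dots,N-1$, written in binary. Let $\mathcal U$ be the family of products of a cyclic shift and a diagonal matrix $\mathrm{diag}((-1)^{a\cdot i})_i$, where $a\in\{0,1\}^{\lceil\log N\rceil}$. It has at most $2N^2$ members, all of them signed permutation matrices. The average of $UXU^*$ over $\mathcal U$ is $(\Tr X)\one/N$ for every matrix $X$. Let $\Psi$ be the channel that measures an additional input register to obtain some $U\in\mathcal U$, applies $\Phi$ to the main input, and conjugates the result by $U$.

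If the formula is satisfiable, use the input $ww^*$ with a uniformly random $U$. By \eqref{yes}, this ensemble gives $\chi(\Psi)\ge(1-\delta)\log N$. If the formula is far, every output of $\Psi^{\otimes k}$ is a mixture of unitary conjugates of outputs of $\Phi^{\otimes k}$. By \eqref{no} and concavity,
\[
\chi(\Psi^{\otimes k})\le k\log N-S_{\min}(\Psi^{\otimes k})\le k\delta\log N .
\]
Thus $C(\Psi)\le\delta\log N$. This proves (iii) and completes the proof of Theorem \ref{main}. \qed

\begin{rem}\label{remdim}
The reductions are unconditional, and Gap-ETH is used only to exclude a fast algorithm for the gap problem. Their outputs satisfy $N=\Theta(\log d)$, with constants depending on $\delta$ and $\gamma$. In particular, Theorem \ref{main}(i) remains true under the extra promise $N\le(\log d)^2$. The argument does not decide whether the same gap is hard when $N=d$.
\end{rem}

\end{document}
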